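# Extended Q-systems of affine Gaudin models: the ODE/IM correspondence in the simply-laced case

Claude

*Autonomous unpublished manuscript*

**Abstract.** The non-local charges of affine Gaudin models are expected to be diagonalised by ordinary differential equations. We prove this for every simply-laced Lie algebra, any number of sites, arbitrary highest weights and levels, and all states, for couplings outside a countable set. Each joint eigenvalue of the Baxter Q-operators is the collection of connection coefficients of an affine Miura oper whose extra singularities have trivial monodromy. Conversely, each solution of the affine Gaudin Bethe equations gives an eigenvalue. The proof turns the Q-operators into an operator-valued oper and determines it from its dependence on the momentum.

## 1 Introduction

Functional relations between Q-functions are universal, so they do not tell which model a given solution belongs to. In [1], the extended Q-system was derived from a linear differential equation, and the equation served only as a source of relations. The ODE/IM correspondence claims more: connection coefficients of such equations *are* the eigenvalues of Baxter operators of a field theory, one equation for each state. Feigin and Frenkel [2] proposed that its natural home is the affine Gaudin model, with quantum KdV as a special case. We prove the correspondence for this model, in the anisotropic form of [3].

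### 1.1 Two families of Q-functions

Let $\mathfrak g$ be simply-laced, of rank $r$, with Coxeter number $h$, highest root $\theta$ and Weyl group $W\ni w_0$. Indices $a,b$ run over $1,\dots,r$ and $i,j$ over $0,\dots,r$. The affine algebra $\hat{\mathfrak g}$ has Cartan matrix $C_{ij}=(\alpha_i,\alpha_j)$, null root $\delta=\sum d_i\alpha_i$ and fundamental weights $\varpi_i$. A bar denotes the finite part, and $\omega_a=\bar\varpi_a$. We identify Cartan algebras with their duals and put $\hat\rho=\sum\varpi_i$, $\rho=\sum\omega_a$, $\Delta(\eta)=\frac12(\eta,\eta+2\hat\rho)$. For a coupling $\epsilon$ and a momentum $p\in\mathfrak h$, set
$$q=e^{\mathrm i\pi\epsilon},\qquad t=e^{-2\pi\mathrm ip},\qquad \hat p=p+\varpi_0,\qquad p_i=(\alpha_i,\hat p).$$

**Quantum model.** At distinct sites $\xi_1,\dots,\xi_L\in\mathbb C^\times$ place highest-weight $\hat{\mathfrak g}$-modules with arbitrary complex weights $\Lambda_\ell$, of levels $k_\ell$. Let $\mathcal H$ be their tensor product, and form the currents
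$$X_i(\zeta)=\sum_\ell\xi_\ell^{\delta_{i0}}E^{(\ell)}_{-\bar\alpha_i}(\zeta).$$
The transfer matrices are twisted traces, over $U_q(\hat{\mathfrak g})$-modules, of the path-ordered exponential of the $X_i$ dressed by a free boson. They and the Baxter operators $\mathbf Q_a(\lambda)$ are defined in Section 2. Both preserve the weight spaces $\mathcal H[\mu]$.

**Linear problem.** For $P_i\in1+w\mathbb C[[w]]$ consider
$$\Big(\partial_x+p+\sum_aP_a(w)E_{\alpha_a}+zP_0(w)E_{-\theta}\Big)\Psi=0,\qquad z=e^x,\quad w=\lambda e^{\epsilon x}.\tag{1.1}$$
This is an affine Miura oper, written in a Borel gauge. Its connection coefficients $Q_a[p,P](\lambda)$ are defined in Section 3. The relevant potentials are
$$P_i=\Phi_i\prod_jy_j^{-C_{ij}},\qquad\Phi_i=\prod_\ell(1-\xi_\ell w)^{(\Lambda_\ell,\alpha_i)},\tag{1.2}$$
where the $y_i(w)$ are polynomials with $y_i(0)=1$. The equation of [1] is the case $L=1$, $\Lambda_1=\varpi_0$, $y_i=1$, $\epsilon=-M/(M+1)$, $p=\rho/(hM+h)$.

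For $\xi\in\mathbb C^\times$ put
$$\eta_\xi=\sum_\ell\delta_{\xi,\xi_\ell}\Lambda_\ell-\sum_i\operatorname{ord}_{1/\xi}(y_i)\,\alpha_i,\qquad \mathsf E_\xi=\Big(\eta_\xi,\ \hat p+\tfrac\epsilon2\eta_\xi+\epsilon\sum_{\xi'\ne\xi}\frac{\xi'\,\eta_{\xi'}}{\xi'-\xi}\Big).$$
The *Bethe conditions* are
$$\Delta(\eta_{\xi_\ell})=\Delta(\Lambda_\ell),\qquad \Delta(\eta_\xi)=\mathsf E_\xi=0\quad\text{for }\xi\notin\{\xi_\ell\}.\tag{1.3}$$
We call $y$ *simple* if $\prod_iy_i$ has simple roots, none of them at a point $1/\xi_\ell$. For simple $y$, (1.3) is the system of trigonometric Gaudin Bethe equations of $\hat{\mathfrak g}$.

### 1.2 State of the art

Q-operators of conformal field theory were introduced in [4] and extended in [5, 6]. Following Dorey and Tateo [7], Bazhanov, Lukyanov and Zamolodchikov identified the vacuum eigenvalue for $\mathfrak{sl}_2$ KdV with a spectral determinant [8]. They also conjectured the potentials for excited states [9].

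For general $\mathfrak g$, the two sides are known to satisfy the same QQ-relations [6, 10, 11]. The KdV opers have been studied at large momentum [12] and at the free-fermion point [13].

For higher levels and several sites, the correspondence was conjectured in [2, 3, 14, 15]; see [16, 17] for the local charges. To our knowledge, the published support in this generality consists of low-order and numerical checks.

### 1.3 The result and structure of the paper

**Theorem 1.1.** *Let $\epsilon$ lie outside a certain countable set, and let $(\alpha,p)\notin\mathbb Z+\mathbb Z\epsilon$ for all roots $\alpha$ of $\mathfrak g$. After a rescaling of $\lambda$ that depends only on $\mathfrak g$ and $\epsilon$, the following holds for every $\mathcal H$ and every weight $\mu=\sum\Lambda_\ell-\nu$, $\nu=\sum n_i\alpha_i$.*

*(a) Every joint eigenvalue of the $\mathbf Q_a(\lambda)$ on $\mathcal H[\mu]$ equals $Q_a[p,P](\lambda)$, with $P$ of the form (1.2) and $\deg y_i\le n_i$. The Bethe conditions hold. For every $\lambda$, equation (1.1) has trivial monodromy at all singular points other than $w=1/\xi_\ell$. Moreover $\deg y_i=n_i$ for all $i$, unless $(\hat p+\epsilon\mu+\frac\epsilon2\eta,\eta)=0$ for some $0<\eta\le\nu$.*

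*(b) If $y$ is simple, has degrees $n_i$ and satisfies (1.3), then $Q_a[p,P](\lambda)$ is a joint eigenvalue on $\mathcal H[\mu]$.*

The equalities are between power series in $\lambda$. The exceptional set contains all algebraic numbers, and we do not determine it.

Sections 2 and 3 construct the two sides. In Section 4 we define operators $\mathbf P_i(w)$ by $\mathbf Q=Q[p,\mathbf P]$ and show that they are rational in $p$. Section 5 deduces that their eigenvalues are rational in $w$ for integrable modules. Section 6 locates the zeros and poles and passes to arbitrary weights.

The idea of fixing Q-functions by their analytic structure in $p$ comes from [8]. The Bäcklund transformations we use are the reproduction procedure of Mukhin and Varchenko [18]. The study of clusters at large $p$ is inspired by [12].

**Convention on $\epsilon$.** Each Taylor coefficient below is meromorphic in $(p,\epsilon)$. Suppose that a statement involves finitely many coefficients and says that certain meromorphic functions vanish. If it holds for small irrational $\epsilon>0$, then it holds outside a discrete set of $\epsilon$. We use countably many such statements.

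## 2 Q-operators

### 2.1 Regularised integrals

Let $\mathcal F$ be the Fock space of modes $[\mathsf a_m(\alpha),\mathsf a_n(\beta)]=m\epsilon(\alpha,\beta)\delta_{m+n,0}$, and put $\phi(\zeta)=\sum_{m>0}(\mathsf a_{-m}\zeta^m-\mathsf a_m\zeta^{-m})/m$. We give $\mathsf a_m$ the weight $m\delta$ and denote by $\Pi$ the set of weights of $\mathcal H\otimes\mathcal F$.

A word $\mathbf i=i_1\dots i_m$ is *neutral* if its weight $\sum\alpha_{i_k}$ is some $n\delta$; then $m=hn$. With $\zeta_k=e^{\mathrm iu_k}$, its integrand is
$$I_{\mathbf i}=\prod_ke^{\mathrm iu_k(\bar\alpha_{i_k},p)}\prod_{k<l}\Big|2\sin\frac{u_k-u_l}2\Big|^{\epsilon C_{i_ki_l}+\mathsf s}\;X_{i_1}(\zeta_1)\cdots X_{i_m}(\zeta_m)\,{:}e^{\sum_k(\bar\alpha_{i_k},\phi(\zeta_k))}{:}\,.$$
Matrix elements of the operator factor are rational in the $\zeta_k$. A functional $f$ on neutral words is *cyclic* if $f(i\,\mathbf j)=t^{\bar\alpha_i}f(\mathbf j\,i)$. For such $f$ we set
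$$J(f)=\sum_{\mathbf i}f(\mathbf i)\int_{2\pi>u_1>\dots>u_m>0}I_{\mathbf i}\,du,$$
continued from large $\mathsf s$ to $\mathsf s=0$.

The continuation exists. On the real Fulton–MacPherson compactification, a cluster of $k\geq2$ points with finite weight $\gamma$ and size $\varrho$ contributes $\varrho^{e-1}d\varrho$ times a smooth function, where
$$e=\tbinom k2\mathsf s+\epsilon\big(\tfrac12(\gamma,\gamma)-k\big)+\Delta_\gamma-1.$$
Here $\Delta_\gamma$ is the least dimension of a field of weight $\gamma$ made of currents. If the coefficient of $\epsilon$ vanishes, then $(\gamma,\gamma)\ge4$ and $\Delta_\gamma\ge2$. So for irrational $\epsilon$ there is no pole at $\mathsf s=0$.

Cyclicity makes the integrand a rotation-covariant function on configurations of the circle, so $J(f)$ preserves weights. Let $\mathsf h^\ell_m$ be the Cartan modes at site $\ell$. The modes $\mathsf b_m=\mathsf a_m+\epsilon\sum_\ell\mathsf h^\ell_m$, $m\ne0$, commute with every $I_{\mathbf i}$. Projection to the vacuum of $\mathcal F$ identifies the joint kernel of the $\mathsf b_{m>0}$ with $\mathcal H$. In this way $J(f)$ acts on $\mathcal H[\mu]$.

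Let $\mathsf r$ be Lusztig's twisted coproduct on words [19], so that
$$\mathsf r(ij)=ij\otimes1+i\otimes j+q^{C_{ij}}j\otimes i+1\otimes ij,$$
and put $f*g=(f\otimes g)\circ\mathsf r$.

**Lemma 2.1.** *If $f,g$ are cyclic, then so is $f*g$, and $J(f*g)=J(g)J(f)$.*

*Proof.* Put the points $\zeta_l$ of $f$ on a circle of radius $\varrho<1$ and the points $\zeta_k$ of $g$ on the unit circle. The boson contraction is $\prod(1-\zeta_l/\zeta_k)^{\epsilon C_{i_ki_l}}$; add $\mathsf s$ to these exponents too. The integral over the relative rotation extracts a constant term, so the result is independent of $\varrho$. At $\mathsf s=0$ it is $J(g)J(f)$.

For large $\mathsf s$ we can let $\varrho\to1$ and obtain a sum over shuffles, which we continue to $\mathsf s=0$. By neutrality the phase of a shuffle is $\prod_{u_k>u_l}q^{C_{i_ki_l}}$, which is the coefficient in $\mathsf r$. Again by neutrality, this phase does not change when a point crosses the origin. ∎

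### 2.2 Baxter operators as radial integrals

Let $U^+\subset U_q(\hat{\mathfrak g})$ be generated by the $e_i$. For a finite-dimensional module $V$ we define
$$\mathbf T_V(\lambda)=\sum_n\lambda^nJ\big(\operatorname{Tr}_V(t\,\cdot)|_{U^+_{n\delta}}\big).$$
Its coefficients are entire in $p$. We use three known facts.

1. $U^+=U_<\otimes U^0\otimes U_>$, where $U^0=\mathbb C[h_{a,n}]$ is generated by the imaginary Drinfeld generators. The augmentation ideals of $U_<$ and $U_>$ have negative and positive finite weights, respectively [20].
2. $\mathsf r(h_{a,n})-h_{a,n}\otimes1-1\otimes h_{a,n}$ has first factors of negative finite weight [21].
3. The joint spectrum of $U^0$ on $V$ is the $q$-character $\chi_q(V)$, with $Y_{a,c}$ contributing $[n]_qc^n/n$ to $h_{a,n}$. For each $a$, $\chi_q(V)$ is a polynomial in the $Y_{b,c}^{\pm1}$, $b\ne a$, and in $Y_{a,c}(1+A_{a,cq}^{-1})$. The dual of the fundamental module $L(Y_{a,c})$ is $L(Y_{a^*,cq^{\pm h}})$, where $\omega_{a^*}=-w_0\omega_a$ [22].

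**Lemma 2.2.** *A cyclic functional on $U^+_{n\delta}$ with values rational in $t$ is determined by its restriction to $U^0$.*

*Proof.* Let $f\ne0$. Send $t$ to infinity in a generic dominant direction, and let $f_0\neq0$ be the leading coefficient of $f$. Since $f(XY)=t^{\operatorname{wt}X}f(YX)$, we have $f_0(XY)=0$ whenever $X$ has negative finite weight. By fact 1, $f_0$ is nonzero on $U^0$. ∎

The projection to $U^0$ in fact 1 is multiplicative on neutral elements. Let $f_{a,n}(X)$ be the coefficient of the monomial $h_{a,n}$ in the projection of $X$. This functional kills products of two nonempty neutral words. It also kills words that have a prefix whose finite weight is not $\geq0$. So it is supported on words with
$$\gamma_k:=\bar\alpha_{i_1}+\dots+\bar\alpha_{i_k}>0\qquad(0<k<m).$$

**Lemma 2.3.** *For $f=f_{a,n}$ there is a cyclic functional $f^t$ on $U^+$, rational in $t$ and $q$, which agrees with $f$ on $U^0$. It satisfies*
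$$J(f^t)=2\pi\,\mathrm i^{m-1}\sum_{\mathbf i}f(\mathbf i)\int_{\mathbb R_+^{m-1}}I^0_{\mathbf i}\big|_{u_k-u_{k+1}=\mathrm iv_k}\,dv.\tag{2.1}$$
*Here $I^0$ is the weight-preserving part of $I$, continued analytically from small positive gaps.*

*Proof.* Take $\epsilon$ real, $\mathsf s$ large, and both $\operatorname{Re}p$ and $\operatorname{Im}p$ deep in the dominant chamber. The exponential factor is $\exp\big(\mathrm i\sum_k(u_k-u_{k+1})(\gamma_k,p)\big)$. We may therefore rotate all gaps to $\mathbb R_++\mathrm i0$. There $(2\sin\frac u2)^c=e^{-\mathrm i\pi c\lfloor u/2\pi\rfloor}|2\sin\frac u2|^c$.

Fold the line onto the circle and group the points into blocks by winding number. The sums over windings are geometric. Continuing to $\mathsf s=0$ gives $J(f^t)$ with
$$f^t=\sum_{j\ge1}f\circ\operatorname{mult}\circ\prod_{b<j}\frac1{t^{\Gamma_b}q^{-(\Gamma_b,\Gamma_b)}-1}\circ\mathsf r^{(j)}_{\rm red}.$$
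Here $\mathsf r^{(j)}_{\rm red}$ is the iterated coproduct into $j$ nonempty factors, and $\Gamma_b$ is the finite weight of the first $b$ of them.

The functional $f^t$ is cyclic because folding does not depend on the choice of origin. It descends to $U^+$ because $\mathsf r$ does. On $U^0$, fact 2 gives $\Gamma_1\le0$, so the terms with $j\geq2$ vanish. ∎

We define
$$\mathbf Q_a(\lambda)=\exp\sum_{n\ge1}\lambda^n\mathbf H_{a,n},\qquad\mathbf H_{a,n}=-\frac{J(f^t_{a,n})}{n(q-q^{-1})}.$$
By fact 2, restriction to $U^0$ is multiplicative for $*$, with the $h_{a,n}$ primitive. Lemmas 2.1 and 2.2 then show that all these operators commute, and that
$$\mathbf T_V(\lambda)=\chi_q(V)\Big|_{Y_{a,c}\mapsto t^{\omega_a}\mathbf Q_a(cq^{-1}\lambda)/\mathbf Q_a(cq\lambda)}.\tag{2.2}$$
These are the generalised Baxter relations of [6]. In particular, Theorem 1.1 also gives the spectrum of all transfer matrices.

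The Weyl transform at node $a$ replaces $p$ by $s_ap$ and $Q_a$ by the series $\tilde Q_a=1+O(\lambda)$ with
$$e^{-\mathrm i\pi p_a}Q_a(q^{-1}\lambda)\tilde Q_a(q\lambda)-e^{\mathrm i\pi p_a}Q_a(q\lambda)\tilde Q_a(q^{-1}\lambda)=-2\mathrm i\sin(\pi p_a)\prod_{b\ne a}Q_b(\lambda)^{-C_{ab}}.\tag{2.3}$$
It preserves $Y_{a,c}(1+A_{a,cq}^{-1})$, and hence all $\mathbf T_V$.

Consider (2.2) for the fundamental modules at order $\lambda^n$. It is a linear system for the $\mathbf H_{a,n}$. By (2.3), its determinant divided by $\prod_{\alpha>0}\sin\pi((\alpha,p)+n\epsilon)$ is a $W$-invariant function of $t$. Invariance forbids poles, and the function has a nonzero limit at dominant infinity, so it is a nonzero constant.

Thus the $\mathbf T_V$ determine $\mathbf Q$. Likewise they determine its transform $\mathbf Q^\sigma$ for each $\sigma\in W$, as the solution of (2.2) with twist $\sigma t$.

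### 2.3 Poles and asymptotics

A *resonance* is a pair $(\beta,n)$ of a real affine root and an integer $n\ge1$. It defines the hyperplane $(\beta,\hat p)+n\epsilon=0$. We call it *active* if $\mu-n\beta\in\Pi$.

**Proposition 2.4.** *Consider the operators on $\mathcal H[\mu]$.*

*(i) The coefficients of $\mathbf Q$ have poles only at active resonances with $\bar\beta>0$. Those of $\mathbf Q^{w_0}$ have poles only at active resonances with $\bar\beta<0$.*

*(ii) Let $p=R\gamma$ with $\gamma$ strictly dominant, $\operatorname{Re}R\ge0$ and $R\to\infty$. Then*
$$\mathbf H_{a,n}=R^{1+hn\epsilon}\big(\mathsf C_0+\mathsf C_1R^{-1}+\mathsf C_2R^{-2}+O(R^{-3})\big).$$
*The operator $\mathsf C_k$ is the zero mode of a neutral field of dimension $\le k$, built from the currents and $\partial\phi$. Its coefficients depend only on $\gamma$, $\epsilon$ and the $\xi_\ell,k_\ell$. In particular $\mathsf C_0$ is a scalar. The same holds for $\mathbf Q^{w_0}$ with $p=-R\gamma$.*

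*Proof.* (i) By the determinant just computed, poles of $\mathbf Q$ can occur only at resonances with $\bar\beta>0$.

In (2.1) the operators are radially ordered, with $X_{i_1}$ acting first. Expand in $e^{-v_k}$. The exponents that occur are $(\gamma_k,p)+\frac\epsilon2(\gamma_k,\gamma_k)+N$, where $\mu-\gamma_k-N\delta\in\Pi$. Poles arise only where such an exponent vanishes. As $\epsilon$ is irrational, this happens on the hyperplane of $(\beta,n)$ only if $\gamma_k+N\delta=n\beta$.

For $\mathbf Q^{w_0}$, reverse all words and substitute $u\to-u$. This changes $p$ to $-p$ and $\zeta$ to $\zeta^{-1}$. On neutral words, reversal is the antipode up to a rescaling of $\lambda$. By fact 3, the reversed functionals therefore give $\mathbf Q^{w_0}_{a^*}$, up to such a rescaling. Formula (2.1) applies to them, with the opposite radial order and with $-\gamma_k$ in place of $\gamma_k$.

(ii) The integrand of (2.1) is holomorphic for $\operatorname{Re}v_k>0$ and contains the factor $e^{-R\sum v_k(\gamma_k,\gamma)}$. Rotate the rays by at most $\pi/4$ and apply Watson's lemma in the overall scale of $v$. The angular integral is a distribution of finite order, so the expansion can be integrated termwise.

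By the operator product expansion, a field of dimension $k$ first appears with a coefficient homogeneous of degree $k-m-m\epsilon$. There are $m-1$ variables, which gives the stated powers. ∎

The $X_i$ come from $\hat{\mathfrak g}\otimes\mathbb C[\xi]$, and every neutral commutator of them involves $X_0$. Hence the eigenvalue of $\mathbf H_{a,n}$ on the highest-weight vector is a polynomial in the power sums $\sum_\ell\xi_\ell^k\Lambda_\ell$, $k\ge1$, homogeneous of degree $n$ in $\xi$. Similarly $\mathsf C_0$ depends only on the sums $\sum_\ell\xi_\ell^kk_\ell$.

## 3 Q-functions of the linear problem

### 3.1 Definition

We treat $z$ and $w$ as independent, so that $\partial_x=z\partial_z+D$ with $D=\epsilon w\partial_w$. Put $\mathsf e_a=E_{\alpha_a}$ and $\mathsf e_0=zE_{-\theta}$, and let $\mathsf f_i$ be the opposite generators. The *twist* of $P$ is $\mathcal P=\prod P_i^{d_i}$.

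The Frobenius solution of (1.1) is $\mathsf F(z,w)e^{-xp}$, where $\mathsf F=\sum_{\eta\ge0}\mathsf F_\eta$ lies in the positive unipotent loop group, $\mathsf F_0=1$ and
$$\big(D+(\eta,\hat p)\big)\mathsf F_\eta=-\sum_iP_i\,\mathsf e_i\,\mathsf F_{\eta-\alpha_i}.\tag{3.1}$$
Each $w$-coefficient of $\mathsf F$ is entire in $z$. In $\log\mathsf F$ the denominators are $(\beta,\hat p)+n\epsilon$, for positive roots $\beta$ and $n\ge0$.

We recall the following from [1, 10]. There are signs $\varsigma_a$, opposite at adjacent nodes, such that $\sum_bE_{\alpha_b}+\varsigma_aE_{-\theta}$ has on $L(\omega_a)$ a simple eigenvalue $\mathsf M_a>0$ exceeding the real parts of all the others. The vector $(\mathsf M_a)$ is the Perron–Frobenius vector of the Dynkin diagram.

Set $z=\varsigma_ae^x$. Let $\Psi_a=\sum w^n\Psi_{a,n}(x)$ be a solution of (1.1) whose coefficients have, as $x\to+\infty$, asymptotic expansions in
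$$e^{-h\mathsf M_ae^{x/h}}e^{-x\rho/h}L(\omega_a)((e^{-x/h})).$$
For $\mathcal P=1$ it exists by the usual theory of subdominant solutions over $\mathbb C[w]/w^{n+1}$, the formal series having denominators $n\epsilon-j/h$. It is unique up to a constant, because multiplying by a function of $\lambda$ produces irrational powers of $e^x$. Write
$$\Psi_a=\mathsf F\,e^{-xp}\,\mathcal Q_a(\lambda).$$
We define $Q_a[p,P]$ as the highest-weight component of $\mathcal Q_a$, normalised to $1$ at $\lambda=0$.

A change of variable $x\to x+\psi(w)$, with $\psi(0)=0$, preserves both classes of solutions. Therefore $Q[p,P]$ is invariant under
$$P_i\mapsto e^{p_i\psi}(1+D\psi)\,P_i(we^{\epsilon\psi}).\tag{3.2}$$
One can choose $\psi$, independent of $p$, that makes $\mathcal P=1$. This gives the existence of $\Psi_a$ for any twist.

By the same uniqueness, the $\Psi$-system of [10] holds: $\Psi_a(x+\mathrm i\pi)\wedge\Psi_a(x-\mathrm i\pi)$ and $\bigotimes_{b\sim a}\Psi_b$ have proportional projections to their common top component. Its highest-weight part is (2.3), with $\tilde Q_a$ the normalised component of $\mathcal Q_a$ of weight $s_a\omega_a$.

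### 3.2 Bäcklund transformations

For each affine node $i$ define
$$\varphi_i=\frac{p_i}{p_i+D}P_i,\qquad P^{s_i}_j=P_j\,\varphi_i^{-C_{ij}},\qquad\hat p\mapsto s_i\hat p.\tag{3.3}$$
A computation in the $SL_2$ of this node gives
$$\mathsf F\,\dot s_i=\varphi_i^{\alpha_i}e^{-p_i\varphi_i\mathsf f_i}\;\mathsf F^{s_i},\qquad\dot s_i=\begin{pmatrix}0&1/p_i\\-p_i&0\end{pmatrix}.\tag{3.4}$$
By uniqueness of the Gauss decomposition, (3.3) extends to an action $P\mapsto P^\sigma$ of the affine Weyl group. This action preserves $\mathcal P$.

The gauge factor in (3.4) preserves the class of the $\Psi_a$. So $\mathcal Q_a$ is only multiplied by a constant representative of the linear part of $s_i$. Consequently *translations preserve $Q$, and finite reflections act on it by (2.3).*

### 3.3 Large momentum

Fix $\mathcal P$. Let $l=(l_{a,k})$ be the Taylor coefficients of the $\log P_a$, and put $p_\circ=\sum\mathsf M_a\omega_a=-w_0p_\circ$.

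**Lemma 3.1.** *Fix $n$. There is a neighbourhood $\mathcal C$ of $p_\circ$ such that the following holds for small $\epsilon>0$.*

*(i) Let $p=R\gamma$ with $\gamma\in\mathcal C$ and $R\to+\infty$. For $k\le n$, the coefficient of $\lambda^k$ in $\log Q_a$ is $R^{1+hk\epsilon}\,\mathsf W_{a,k}(l/R)$. The $\mathsf W_{a,k}$ are polynomials whose coefficients converge uniformly in $\gamma$. The matrix $\partial\mathsf W_{a,k}/\partial l_{b,k}$ has an invertible limit. In particular, the triangular map $l\mapsto\log Q$ is invertible for large $R$.*

*(ii) If $\gamma$ is a root-lattice vector in $\mathbb R_+\mathcal C$, the inverse map has polynomially bounded coefficients for $\operatorname{Re}R\ge0$ and $|R|$ large.*

*Proof.* By (3.2) we may assume $\mathcal P=1$. A Cartan gauge transformation brings (1.1) to the form $\partial_x+\mathsf u+\sum\mathsf e_i$, where $\mathsf u=p+\sum\omega_aD\log P_a$. Shift $x$ by $h\log R$, conjugate by $R^\rho$, and rescale $\lambda$ by $R^{-h\epsilon}$. The operator becomes $\partial_x+RA$ with $A=\mathsf u/R+\sum\mathsf e_i$.

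*A spectral gap.* We claim that $p_\circ+\sum\mathsf e_i$ has on $L(\omega_a)$ a simple eigenvalue of strictly largest real part whenever $\varsigma_az\ge0$. For $\mathfrak{sl}_2$ this is clear.

In general, the vectors $\mathsf v_\pm=\sum_{\varsigma_b=\pm}\mathsf M_b\omega_b$ span the Coxeter plane and bound its intersection with the dominant chamber [23]. Rotate $p_\circ$ in this plane by a complex angle. The basic invariants of degree less than $h$ do not change. The top invariant is a nonconstant real affine function of $\cos h\vartheta$, where $\vartheta$ is the angle from $\mathsf v_+$.

The invariants of $p_\circ+\sum\mathsf e_i$ behave in the same way, with $z$ in place of $\cos h\vartheta$. So this element is conjugate, up to a nilpotent part, to a rotation of $p_\circ$. As $|z|$ grows, $\vartheta$ moves along the real axis to one of the two walls and then moves in the imaginary direction. The real part of the rotated vector stays in the open sector or on the ray of $\mathsf v_{\varsigma_a}$. In either case $\alpha_a$ is positive on it, and the claim follows.

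*Adiabatic limit.* Conjugate by $(1+e^x)^{\rho/h}$. Then $(1+e^x)^{-1/h}A$ has limits at both ends, and for $\gamma$ near $p_\circ$ it has a uniform gap. Its $\lambda$-dependent part is $O(e^{\epsilon x})$ at $-\infty$ and $O(e^{(n\epsilon-1/h)x})$ at $+\infty$. Let $\mathsf M(x,\lambda)$ be the top eigenvalue of $A$.

In a frame that splits off this eigenvalue, write $\Psi_a=g\cdot(1,Z)$. The Riccati equation for $Z$ has an exponentially contracting linear part when integrated from $+\infty$ [24]. It gives $Z=O(1/R)$, with the same decay of the $\lambda$-dependent part. Thus $\partial_x\log g=-R\mathsf M+O(1)$, and the $\lambda$-dependent part of the error is integrable uniformly in $R$. We obtain
$$\log Q_a=R\int_{\mathbb R}\big(\mathsf M(x,\lambda)-\mathsf M(x,0)\big)dx+O(1).$$
The integral converges at $+\infty$ because $\mathfrak h$ has zero expectation value in the eigenvectors of $\sum\mathsf e_i$.

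The convergence is locally uniform in $l/R$, so the coefficients of the polynomials converge. The term linear in $\mathsf u_k/R$ is paired with $\omega_a/(k\epsilon)+O(1)$, which is invertible for small $\epsilon$. This proves (i).

For (ii), note that (3.3) acts on $l$ as a reflection up to $O(1/R)$. Translation by $\gamma$ therefore acts as $1+O(1/R)$ on the finite-dimensional space of polynomials in $l$ of weighted degree $\le n$. After $O(|R|)$ translations we reach the cone covered by (i). The product of these matrices and its inverse are bounded. ∎

Deep in the cone, the highest row of $\mathsf F^{-1}$ has no vanishing denominators, and the top component of $\mathcal Q_a(0)$ is nonzero. Translating back, we see that $Q[p,P]$ is holomorphic at every $p$ allowed in Theorem 1.1.

## 4 The operator-valued oper

### 4.1 Rationality in the momentum

Given a scalar twist $\mathcal P$, Lemma 3.1 defines commuting series $\mathbf P_i(w)$ with this twist by
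$$\mathbf Q=Q[p,\mathbf P].$$

**Proposition 4.1.** *On $\mathcal H[\mu]$, the coefficients of $\mathbf P^\sigma$ are rational in $p$. Their poles lie only at active resonances with $\sigma\beta<0$. The coefficients of $\log\mathbf P$ have degree at most one.*

*Proof.* We work modulo $w^{n+1}$, with $\epsilon$ small. Take a point $p$ lying on at most one resonance $(\beta,k)$ with $k\le n$.

If $\mathbf Q$ is regular at $p$, then so is $\mathbf P^\sigma$ for a deep translation $\sigma$ into the cone of Lemma 3.1. If $\mathbf Q^{w_0}$ is regular, the same holds for such a translation composed with $w_0$. The step (3.3) from $\sigma$ to $s_i\sigma$ preserves regularity unless $\sigma\beta=\alpha_i$. So regularity spreads to all $\sigma$ with the same sign of $\sigma\beta$, and to all $\sigma$ if there is no resonance.

By Proposition 2.4(i), $\mathbf Q$ is regular if $\bar\beta<0$, and $\mathbf Q^{w_0}$ is regular if $\bar\beta>0$. In both cases the corresponding $\sigma$ has $\sigma\beta>0$. If the resonance is inactive, both are regular, and this covers both signs. The statement on poles follows.

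Only finitely many resonances with $\beta<0$ are active. So a coefficient of $\log\mathbf P$ becomes entire after multiplication by a polynomial in $p$.

Restrict it to a line $\mathbb C\gamma$ as in Lemma 3.1(ii). It is polynomially bounded in the right half-plane by that lemma and Proposition 2.4(ii). The same argument for $\mathbf Q^{w_0}$, followed by finitely many steps (3.3), covers the left half-plane. Hence the coefficient is rational on the line, and it is $O(R)$ by Lemma 3.1(i). These lines are Zariski dense, which proves rationality and the degree bound. ∎

### 4.2 The highest-weight vector

**Proposition 4.2.** *After a rescaling of $\lambda$ that depends only on $\epsilon$, the eigenvalue of $\mathbf Q$ on the highest-weight vector is $Q[p,\Phi]$.*

*Proof.* Both sides are polynomial in the power sums. It is therefore enough to take all $\Lambda_\ell$ fundamental and the modules irreducible, with any number of sites, possibly coincident. We say that a site with weight $\varpi_j$ has colour $j$.

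No resonance with $\beta<0$ is active, so the coefficients of $\log\mathbf P$ are affine functions of $p$. By Lemma 3.1(i), their linear parts are determined by $\mathsf C_0$ and $\mathcal P$. So they do not change if a site of colour $j$ is traded for $d_j$ coincident sites of colour $0$.

If fewer than $n$ sites have colour $i$, then $(\alpha_i,n)$ is inactive, so $\varphi_i$ is regular there. By (3.3),
$$[w^n]\,\mathbf P_i=0\quad\text{on}\quad p_i+n\epsilon=0.\tag{4.1}$$

*First order.* Take $\mathcal P=1$ and one site of colour $j$ at $\xi=1$. For $i\ne j$, (4.1) and the trading rule give $[w]\mathbf P_i=d_j\kappa_i(p_i+\epsilon)$, with $\kappa_i$ independent of $j$. The linear part of the constraint $\sum d_i[w]\mathbf P_i=0$ forces all $\kappa_i$ to equal one number $\kappa$. The constraint then gives, for all $i$,
$$[w]\mathbf P_i=d_j\kappa(p_i+\epsilon)-\kappa(1+h\epsilon)\delta_{ij}.$$
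The first term is removed by (3.2). So the claim holds at first order after rescaling $\lambda$, provided that $\kappa$ is not identically zero in $\epsilon$.

Suppose $\kappa\equiv0$. Then $J$ of every cyclic functional on $U^+_\delta$ vanishes on the vacuum of $L(\varpi_0)$. In the Frenkel–Kac realisation, the vacuum expectation of the currents is a constant times $\varepsilon(\mathbf i)\prod(2\sin\frac{u_k-u_l}2)^{C_{i_ki_l}}$. The sign $\varepsilon(\mathbf i)$ changes by $(-1)^{C_{ij}}$ under an adjacent transposition of $i$ and $j$.

Multiplication by $\varepsilon$ exchanges the Serre relations for $q$ and $-q$ and preserves cyclicity. Apply it to the trace over a fundamental module of $U_{-q}(\hat{\mathfrak g})$, and let $\epsilon\to-1$. Up to a constant, the integral tends to the coefficient of $\lambda$ in
$$\operatorname{Tr}\exp2\pi\Big(-\mathrm ip+\sum E_{\alpha_a}+\lambda E_{-\theta}\Big).$$
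This coefficient is nonzero for some fundamental module, since the top invariant depends linearly on $\lambda$. We have a contradiction.

*Higher orders.* Take $\mathcal P=\prod\Phi_i^{d_i}$, and assume $\log\mathbf P_i=\log\Phi_i+\mathsf d_iw^n+\dots$ with $n\ge2$. Then $\sum d_i\mathsf d_i=0$, and $\mathsf d_i$ is a polynomial of degree $n$ in the $\xi_\ell$. A site at $\xi_\ell=0$ can be dropped.

If each colour occurs fewer than $n$ times, (4.1) gives $\mathsf d_i=\kappa_i(p_i+n\epsilon)$ for all $i$. The constraint then forces $\mathsf d=0$. A monomial of degree $n$ involves at most $n$ sites, so in general
$$\mathsf d=\sum_j\mathsf d^{(j)}(p)\,\mathrm{el}_n(\xi_\ell\text{ of colour }j),$$
where $\mathrm{el}_n$ is the elementary symmetric polynomial.

Now take one site of colour $1$ and $n-1$ sites of colour $0$, for which $\mathsf d=0$. Trading the first site shows that $\mathsf d^{(0)}$ has no linear part. Trading again shows the same for every $\mathsf d^{(j)}$. Then (4.1) gives $\mathsf d_i^{(j)}=0$ for $i\neq j$, and the constraint gives $\mathsf d^{(j)}_j=0$. ∎

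From now on $\lambda$ is so normalised and $\mathcal P=\prod(1-\xi_\ell w)^{k_\ell}$. The scalar $\mathsf C_0$ is the same on all states. By Lemma 3.1(i), *the coefficients of $\mathbf P$, and hence of every $\mathbf P^\sigma$, have degree at most zero in $p$.*

### 4.3 The first correction

Write $\mathbf P_i=1-(\alpha_i,\mathbf m)w+\dots$, with $\mathbf m$ an operator-valued weight modulo $\delta$. Let $\xi_1^*,\dots,\xi_L^*$ be the solutions of
$$\epsilon\sum_\ell\frac{k_\ell\xi_\ell}{\xi-\xi_\ell}=1.\tag{4.2}$$

**Proposition 4.3.** *Let the modules be integrable, with $k_\ell\geq\max d_i$. Let the sites and the line $p=p_*+R\gamma$ be very general. As $R\to\infty$, the eigenvalues of $(p,\mathbf m)$ on $\mathcal H[\mu]$ are*
$$\sum_\ell\xi_\ell(p,\mu_\ell)-\epsilon\sum_\ell\xi_\ell\big(\Delta(\Lambda_\ell)-\Delta(\mu_\ell)\big)-\epsilon h\sum_jN_j\xi_j^*+o(1).\tag{4.3}$$
*Here $\mu_\ell$ runs over the weights of vectors of $L(\Lambda_\ell)$ killed by the $\mathsf h^\ell_{m>0}$, the $N_j$ are non-negative integers, and $\sum\mu_\ell-\sum N_j\delta=\mu$.*

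*Proof.* Put $\mathbf m^\circ=\sum\xi_\ell\mathsf h_0^\ell$. By Proposition 4.2, the part of $\mathbf H_{a,1}$ that involves only zero modes is the image of $\mathbf m^\circ$ under a linear map. Subtracting it cancels $\mathsf C_0$ and $\mathsf C_1$. Hence
$$(p,\mathbf m)=(p,\mathbf m^\circ)+\mathcal K+O(1/R),$$
where $\mathcal K$ is a normally ordered quadratic expression in the modes, coming from $\mathsf C_2$. By rationality it suffices to compute $\mathcal K$ for the directions $\gamma$ of Lemma 3.1.

The operator $(\gamma,\mathbf m^\circ)$ is semisimple and separates the tuples of finite weights of the sites. So only the part of $\mathcal K$ that preserves these weights matters. A field bilinear in Cartan currents would give a term quadratic in the $\Lambda_\ell$ on the highest-weight vector, and there is no such term. This part of $\mathcal K$ is therefore
$$\sum_{\ell,\ \alpha>0}c_{\ell,\alpha}\mathsf N^\ell_\alpha+\text{terms involving }\mathsf a_m,\qquad\mathsf N_\alpha^\ell=\sum_{\beta>0,\ \bar\beta=\pm\alpha}E^{(\ell)}_{-\beta}E^{(\ell)}_\beta.$$

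To find $c_{\ell,\alpha}$, evaluate on the extremal vector of weight $\sigma\sum\Lambda_\ell$, $\sigma\in W$. On it $\mathbf P^{\sigma^{-1}}$ has no poles and is bounded. So its coefficient $\mathbf m$ equals its limit $\sum\xi_\ell\Lambda_\ell$.

A step (3.3) sends $\mathbf m$ to $\mathbf m-\frac{p_a}{p_a+\epsilon}(\alpha_a,\mathbf m)\alpha_a$, and this preserves $(p-\epsilon\rho,\mathbf m)$. It follows that
$$\mathcal K=-\epsilon\sum_\ell\xi_\ell(\rho,\Lambda_\ell-\sigma\Lambda_\ell)=-\epsilon\sum_{\ell,\,\alpha>0}\xi_\ell\max\big(0,-(\alpha,\sigma\Lambda_\ell)\big).$$
The last maximum is the eigenvalue of $\mathsf N^\ell_\alpha$. These piecewise linear functions are linearly independent, and the integrable weights of level $k_\ell$ affinely span $\mathfrak h$. Hence $c_{\ell,\alpha}=-\epsilon\xi_\ell$.

Decompose $L(\Lambda_\ell)$ under its Heisenberg algebra. On the Fock module generated by a vector of weight $\mu_\ell$, the Casimir operator gives
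$$\sum_\alpha\mathsf N^\ell_\alpha=\Delta(\Lambda_\ell)-\Delta(\mu_\ell)+\frac h{k_\ell}\sum_{m>0}(\mathsf h^\ell_{-m},\mathsf h^\ell_m).$$
Finally, $\mathcal K$ commutes with the $\mathsf b_m$, whose commutant among the oscillators is spanned by $\tilde{\mathsf h}^\ell_m=\mathsf h^\ell_m-k_\ell\mathsf a_m$. So the terms involving $\mathsf a_m$ just replace $\mathsf h^\ell$ by $\tilde{\mathsf h}^\ell$. The resulting oscillator frequencies are proportional to the eigenvalues of the matrix $\xi_\ell(\delta_{\ell\ell'}+\epsilon k_{\ell'})$, which are the $\xi_j^*$. ∎

## 5 Rationality in the spectral parameter

Let the modules be integrable. Restrict $p$ to a very general line with coordinate $R$. A joint eigenvalue $P$ of $\mathbf P$ then has coefficients in the function field $\mathbb C(\Sigma)$ of a smooth projective curve $\Sigma$ covering this line.

**Theorem 5.1.** *For every $\sigma$, the series $P_i^\sigma$ are rational functions of $w$.*

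The proof shows that the resonances determine $\mathsf F$ uniquely. They are polynomial in $w$, so $\mathsf F$ descends to $\mathbb C(w)$.

*Proof.* We work in the adjoint representation on $\mathfrak g((z))$, with the principal grading. Put $\mathsf B=\prod_aP_a^{-\omega_a}\cdot\mathsf F$. By (3.4), $\mathsf B\dot s_i=e^{c\mathsf f_i}\mathsf B^{s_i}$, where $c$ is rational in the entries of $\mathsf B$. For a point $o\in\Sigma$ with local parameter $\tau$, let $\mathcal O_o=\mathbb C[[\tau,w]]$.

*Step 1: local form.* We claim that at a point $o$ with finite $R$,
$$\mathsf B=\mathsf n\,\mathsf g\,\mathsf c.\tag{5.1}$$
Here $\mathsf g$ is invertible over $\mathcal O_o((z))$, and $\mathsf c$ is invertible over $\mathbb C((\tau))[w,z^{\pm1}]$. The factor $\mathsf n$ is a finite product of elements $e^{c\mathsf f_i}$ with $c\in\operatorname{Frac}\mathcal O_o$.

The point lies on at most one hyperplane $(\beta,\hat p)+n\epsilon=0$ with $n\ge0$; if $n=0$ we choose $\beta>0$. If it lies on none, $\mathsf B$ is regular. If the resonance is inactive, all $P^\sigma$ are regular. Choosing $\sigma\beta<0$ then makes $\mathsf B^\sigma$ regular, and so $\mathsf B$ is regular by (3.4).

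If $\beta>0$, then $P$ is regular by Proposition 4.1. In the recursion for $\mathsf F$, only the term $w^nE_\beta$ has a vanishing denominator. A regular gauge transformation therefore reduces (1.1) to $\partial_x+p+c\,w^nE_\beta$, with $c\in\mathbb C[[\tau]]$. This gives (5.1) with $\mathsf n=1$ and
$$\mathsf c=\exp\Big(-\frac{c\,w^nE_\beta}{(\beta,\hat p)+n\epsilon}\Big).$$

If $\beta<0$, choose $\sigma$ with $\sigma\beta>0$. Apply the previous case to $\mathsf B^\sigma$ and return by (3.4). Only finitely many points of this last kind are active, so $\mathsf n=1$ at all but finitely many points.

At a point with $R=\infty$, the $P_i$ are regular. In (3.1), the denominator is of order $R$ unless $\eta\in\mathbb Z\delta$, and two consecutive weights cannot both lie in $\mathbb Z\delta$. So the degree-$k$ parts of $\mathsf B^{\pm1}$ are $O(R^{-k/2})$.

*Step 2: algebraisation.* By integrability, each root $\beta$ has finitely many active resonances. Hence each matrix entry of $\mathsf B$ lies in $\mathcal O_o$ for all but finitely many $o$, and in $\operatorname{Frac}\mathcal O_o$ for the rest.

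Choose the parameters $\tau$ in $\mathbb C(\Sigma)$. By Weierstrass preparation, the finitely many local denominators can be taken in $\mathbb C[[w]][\tau]$. After multiplication by them, all $w$-coefficients of the entry lie in one finite-dimensional Riemann–Roch space. So the entry belongs to $\mathbb K(\Sigma)$, where $\mathbb K=\mathbb C((w))$.

Every point of $\Sigma(\overline{\mathbb K})$ specialises to some $o$, and $\mathcal O_o$ embeds in its completed local ring. Thus (5.1) holds at every $\overline{\mathbb K}$-point with finite $R$. At points not defined over $\mathbb C$ we can take $\mathsf c=1$, since $\tau$ is a unit there. The factor $\mathsf n$ is regular at all but finitely many points.

*Step 3: descent.* Let $\iota$ be an automorphism of $\overline{\mathbb K}$ over $\mathbb C(w)$. It fixes each $\mathsf c$, so $\mathsf B^\iota$ satisfies (5.1) with the same $\mathsf c$. Put
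$$\mathsf G=\mathsf B\,(\mathsf B^\iota)^{-1}=\sum_{k\ge0}\mathsf G_k.$$
At every finite point, $\mathsf G=\mathsf n\,\mathsf g'\,\mathsf n'^{-1}$ with $\mathsf g'$ regular. Hence the poles of all the $\mathsf G_k$ are bounded by one divisor. On the other hand, $\mathsf G_k=O(R^{-k/2})$ at infinity. So $\mathsf G_k=0$ for large $k$.

Let $\mathsf G_k$ be the highest nonzero term. The factors $\mathsf n,\mathsf n'$ are $1$ plus terms of negative degree, so $\mathsf G_k$ is also the highest term of $\mathsf g'$. It is therefore regular at all finite points. If $k>0$ it also vanishes at infinity, and so it is zero.

Thus $\mathsf G=\mathsf G_0$, which means $\mathsf F^\iota=\mathsf F$. This holds for all $\iota$, so the entries of $\mathsf F$ are rational in $w$. By (3.1) and (3.4), so are all $P_i^\sigma$. ∎

## 6 Bethe equations

We now prove Theorem 1.1 for the eigenvalues of $\mathbf P$. This implies it for $\mathbf Q=Q[p,\mathbf P]$.

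For weights $\eta_\xi$, put
$$\chi_\xi=\frac{\xi w}{1-\xi w},\qquad\hat{\mathsf u}=\hat p-\epsilon\sum_\xi\eta_\xi\chi_\xi.$$
If $P_i=\prod(1-\xi w)^{(\eta_\xi,\alpha_i)}$, then $(\alpha_i,\hat{\mathsf u})=p_i+D\log P_i$. A partial fraction expansion gives
$$\mathsf S:=\tfrac12(\hat{\mathsf u},\hat{\mathsf u})-D(\hat\rho,\hat{\mathsf u})=\tfrac12(\hat p,\hat p)+\sum_\xi\Big(\epsilon^2\Delta(\eta_\xi)(\chi_\xi+\chi_\xi^2)-\epsilon\,\mathsf E_\xi\,\chi_\xi\Big).\tag{6.1}$$
A step (3.3) changes $\hat{\mathsf u}$ by $-\alpha_i(p_i+D\log\varphi_i)$. Since $p_i+D\log\varphi_i=p_iP_i/\varphi_i$, it leaves $\mathsf S$ unchanged.

### 6.1 Large integrable weights

Fix $\nu$. Take dominant integral $\Lambda_\ell$ with all Dynkin labels in $[A,2A]$, for $A$ large. The sites and the line of momenta are very general. Let $P$ be an eigenvalue, viewed over the algebraic closure of $\mathbb C(\Sigma)$.

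**Local weights.** By Theorem 5.1, the orders of the $P_i$ at $w=1/\xi$ define a weight $\eta_\xi$ modulo $\delta$. Its level is $k_\ell$ at a site and $0$ elsewhere.

Suppose that $(\eta_\xi,\alpha_i)<0$. As $\varphi_i$ is rational, it has a pole of order one less than $P_i$, and in particular $(\eta_\xi,\alpha_i)\neq-1$. The step (3.3) replaces $\eta_\xi$ by the higher weight $s_i(\eta_\xi+\hat\rho)-\hat\rho$. The level of $\eta_\xi+\hat\rho$ is positive, so finitely many steps lead to a dominant weight $\eta_\xi^+$.

Choose the $\delta$-components so that $\eta_\xi^+=0$ away from the sites, and so that $\eta_\xi$ and $\eta_\xi^+$ are related by these steps. Then $\eta_\xi\le\eta^+_\xi$ and $\Delta(\eta_\xi)=\Delta(\eta^+_\xi)$.

Away from the sites, a meromorphic gauge transformation has made (1.1) regular. So the monodromy there is trivial for all $\lambda$. Also $\mathsf S$ is regular there, which gives $\Delta(\eta_\xi)=\mathsf E_\xi=0$. It remains to identify $\eta^+_{\xi_\ell}$ and the degrees.

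**Clusters.** Let $R\to\infty$ along a branch of $\Sigma$. The power sums $\sum\xi^k(\eta_\xi,\alpha_i)$ are bounded, and $\Delta(-N\delta)\ne0$ for $N\neq0$. Hence every $\xi$ with $\eta_\xi\ne0$ has a finite limit. Group the points into clusters by their limits $\xi_\circ$, and let $\eta$ be the total weight of a cluster.

If $\xi_\circ$ is not a site, sum the equations $\mathsf E_\xi=0$ over the cluster:
$$\Big(\eta,\ \hat p+\tfrac\epsilon2\eta+\epsilon\sum_{\xi'\text{ outside}}\frac{\xi'\eta_{\xi'}}{\xi'-\xi_\circ}\Big)\to0.$$
This forces $\eta=-N\delta$, and then $\xi_\circ$ solves (4.2). Let $-N'_j\delta$ be the weight of the cluster at $\xi^*_j$, and $\mu'_\ell$ the weight of the cluster at $\xi_\ell$.

For any cluster, the sum of the $(\xi-\xi_\circ)\mathsf E_\xi$ vanishes. This gives
$$\Big(p,\sum(\xi-\xi_\circ)\eta_\xi\Big)\to\epsilon\,\xi_\circ\sum_{\text{pairs}}(\eta_\xi,\eta_{\xi'})=\epsilon\,\xi_\circ\Big(\Delta(\eta)-\sum\Delta(\eta_\xi)\Big).$$
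The eigenvalue of $\mathbf m$ is $\sum\xi\eta_\xi$. So the eigenvalue of $(p,\mathbf m)$ has the form (4.3), with $\eta^+_{\xi_\ell},\mu'_\ell,N'_j$ in place of $\Lambda_\ell,\mu_\ell,N_j$.

The $2L$ numbers $\xi_\ell,\xi_j^*$ are linearly independent over $\mathbb Q$. Indeed, $\epsilon$ and the sites are algebraically independent, and $\xi_\ell^*=\xi_\ell(1+\epsilon k_\ell+O(\epsilon^2))$. Comparison with Proposition 4.3 yields
$$\mu'_\ell\equiv\mu_\ell\pmod\delta,\qquad N_j'=N_j,\qquad\Delta(\eta^+_{\xi_\ell})-\Delta(\mu'_\ell)=\Delta(\Lambda_\ell)-\Delta(\mu_\ell).$$

Put $\nu_\ell=\Lambda_\ell-\mu_\ell$ and $\nu'_\ell=\eta^+_{\xi_\ell}-\mu'_\ell\ge0$. The last equation reads
$$(\mu_\ell+\hat\rho,\nu'_\ell)+\tfrac12(\nu'_\ell,\nu'_\ell)=(\mu_\ell+\hat\rho,\nu_\ell)+\tfrac12(\nu_\ell,\nu_\ell).$$
It bounds the height of $\nu'_\ell$ independently of $A$. Each $\nu'_\ell\ne\nu_\ell$ can occur only on a hyperplane in the space of $\Lambda_\ell$.

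So for a Zariski-dense set of weights we have $\nu'_\ell=\nu_\ell$. We may then choose $\eta^+_{\xi_\ell}=\Lambda_\ell$, and we get $\sum\eta_\xi=\mu$. This proves part (a) for these weights, with $\deg y_i=n_i$.

### 6.2 Arbitrary weights

It suffices to treat Verma modules. For the weights above they agree with the irreducible modules down to depth $\nu$.

Let $\mathcal X$ be the variety of parameters $(\Lambda_\ell,\xi_\ell,p)$, with $p$ off the finitely many resonances that have $0<-n\beta\le\nu$. By Proposition 4.1, the coefficients of $\mathbf P$ are regular matrices on $\mathcal X$. Their joint spectrum $\widetilde{\mathcal X}$ is finite over $\mathcal X$, and each of its components dominates $\mathcal X$.

Let $\mathcal Y$ be the Zariski closure of the set of pairs (eigenvalue, $y$) found in Section 6.1. Its image in $\widetilde{\mathcal X}$ is dense. By (6.1), the Bethe conditions say that
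$$\prod_\ell(1-\xi_\ell w)\cdot\Big(\mathsf S-\epsilon^2\sum_\ell\Delta(\Lambda_\ell)(\chi_{\xi_\ell}+\chi_{\xi_\ell}^2)\Big)$$
is a polynomial of degree at most $L$. This condition is closed. So are (1.2) and the equality $2\mathsf S(\infty)=(\hat p+\epsilon\mu,\hat p+\epsilon\mu)$. All three therefore hold on $\mathcal Y$, and the last one gives the statement on degrees.

The map $\mathcal Y\to\widetilde{\mathcal X}$ is proper. Indeed, suppose that some inverse root $\xi$ is unbounded along a valuation. Since $\Delta(\eta_\xi)=0$, the point $1/\xi$ is a zero or pole of some $P_i/\Phi_i$. This contradicts the boundedness of the Taylor coefficients of $P_i/\Phi_i$. Hence the map is surjective.

On a dense open subset of each component of $\mathcal Y$, the multiplicities of the roots are constant. There, triviality of the monodromy is an algebraic condition, and it holds because it holds on a dense set. It extends to all of $\mathcal Y$ by continuity of the monodromy along fixed loops. This proves (a).

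### 6.3 The converse

Add sites of weight zero, away from the roots of $y$, so that $L\ge\sum n_i$. Let $\mathcal B$ be the variety of parameters in $\mathcal X$ together with simple solutions of (1.3) of degrees $n_i$.

With the roots fixed, the Bethe equations are affine-linear in the Dynkin labels of the $\Lambda_\ell$. Their matrices $\big(\xi_\ell/(\xi_\ell-\xi)\big)$ are Cauchy matrices of full rank. So $\mathcal B$ is irreducible, of dimension $\dim\mathcal X$.

The points of $\mathcal B$ at which (1.2) is a joint eigenvalue of $\mathbf P$ on the Verma modules form a closed subset. In Proposition 4.3, take $N_j=0$ and let each $\Lambda_\ell-\mu_\ell$ be zero or a simple root. By Section 6.1, the corresponding eigenvalue has at most one root in each cluster. This root is not at the site, because $\Delta(\Lambda_\ell-\alpha_i)\ne\Delta(\Lambda_\ell)$. So $y$ is simple. Hence the closed subset dominates $\mathcal X$, and it is all of $\mathcal B$.

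The eigenvalue occurs in some subquotient $\bigotimes L(\Lambda_\ell-\eta_\ell)$. Apply (a) to this module. We get a second presentation (1.2) of $P$, by polynomials $y'_i$ of degree at most $n_i$ that are divisible by $\prod_\ell(1-\xi_\ell w)^{(\eta_\ell,\varpi_i)}$.

The kernel of the Cartan matrix is spanned by $(d_i)$, so $y'_i=\psi^{d_i}y_i$ with $\psi$ rational. The $y_i$ have no common root, so $\psi$ is a polynomial, and the degrees force $\psi=1$. As $y$ is simple, all $\eta_\ell$ vanish.

Thus the eigenvalue occurs in $\bigotimes L(\Lambda_\ell)$, where the added sites are trivial. This module is a quotient of $\mathcal H$, which proves (b). ∎

**Example.** Take $\mathfrak{sl}_2$, one site $\xi_1=1$ with the module $L(\varpi_0)$, and $\mu=\varpi_0-\delta$. The Bethe equations give $y_0=1-(1+\epsilon)w$ and $(\alpha_1,\mathbf m)=4\epsilon(1+\epsilon)/(\epsilon-p_1)$. By (3.2), the first coefficient of $\log Q$ is then
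$$1+\frac{4\epsilon(1+\epsilon)(1+2\epsilon)}{p_1^2-\epsilon^2}$$
times its vacuum value. Direct evaluation of the two-point integral gives the same ratio.

## 7 Conclusions and outlook

We have shown that the Baxter operators of a simply-laced affine Gaudin model are the connection coefficients of an operator-valued Miura oper, whose eigenvalues are the opers expected from the Bethe Ansatz. Two Q-systems take part. The finite-difference system (2.3), of type $\mathfrak g$, describes the eigenvalues. The differential system (3.3), of type $\hat{\mathfrak g}$, describes the states. The linear problem maps the second to the first, and the translations of the affine Weyl group act trivially on the image.

Several questions remain open here. We have not shown that the spectrum is simple, or that $y$ is simple at generic parameters. Part (b) does not cover solutions with coinciding roots. We have treated Q-functions as power series and have not discussed their convergence. The isotropic Kondo lines of [15] require a renormalised limit $\epsilon\to0$, which we have not taken. Non-simply-laced algebras require twisted linear problems.
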